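\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbf E}\newcommand{\Z}{\mathbb Z}
\newcommand{\sC}{\mathsf C}
\newcommand{\cL}{\mathcal L}\newcommand{\cT}{\mathcal T}
\newcommand{\bt}{\bar t}\newcommand{\bs}{\bar s}

\begin{document}
\title[Finite-range spin glasses near the critical temperature]{Mean-field critical behavior for the spread-out Edwards--Anderson spin glass on polynomial scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Ising spin glass with Gaussian couplings of range $W$ on a torus with $N=L^d$ sites, $d\ge8$. Let $W$ be an arbitrarily small power of $L$. We identify a critical point $\beta_c>1$ and prove that the spin glass susceptibility is asymptotic to $(\beta_c^2-\beta^2)^{-1}$ whenever $\beta_c-\beta\gg N^{-1/3}$ is small. Uniformly in large volumes, we also prove that the critical and near-critical two-point function is asymptotic to a random walk Green function, on all scales polynomial in $W$ up to the correlation length. This establishes the predicted exponents $\gamma=1$, $\nu=1/2$, $\eta=0$ on these scales.
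\end{abstract}
\maketitle

\section{Introduction}

Our subject is the spread-out Edwards--Anderson (EA) model without external field in dimension $d\ge8$. Fix $c_0>0$ and write $|x|$ for the sup norm. For large $W$, let $D$ be a probability distribution on $\Z^d$ such that
\[
D(x)=D(-x),\qquad \hat D\ge0,\qquad c_0W^{-d}1_{|x|\le c_0W}\le D(x)\le c_0^{-1}W^{-d}1_{|x|\le W}.
\]
An example is $D(x)=\prod_iW^{-1}(1-|x_i|/W)_+$. On the torus $\Lambda=(\Z/L\Z)^d$, with $L\ge W^2$ and $N=L^d$, the Gibbs measure on $\{-1,1\}^\Lambda$ is proportional to $\exp H(\sigma)$, where
\[
H(\sigma)=\beta\sum_{\{x,y\}\subset\Lambda}\sqrt{D(x-y)}\,g_{xy}\sigma_x\sigma_y
\]
and the $g_{xy}$ are independent standard Gaussians. Write $\la\cdot\ra$ for the Gibbs average over independent replicas $\sigma^1,\sigma^2,\dots$, and $\E$ for expectation over all randomness, replicas included. The overlaps, two-point function and susceptibility are
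\[
q^{ab}(x)=\sigma^a_x\sigma^b_x,\qquad R=\frac1N\sum_xq^{12}(x),\qquad G(x)=\E\la\sigma_0\sigma_x\ra^2,\qquad \chi=\sum_xG(x)=N\E R^2 .
\]

Using the replica method, Harris, Lubensky and Chen~\cite{HLC} predicted mean-field exponents above dimension six. That is, $\chi\approx(\beta_c-\beta)^{-1}$, the correlation length is of order $(\beta_c-\beta)^{-1/2}$, and $G(x)\approx|x|^{2-d}$ at $\beta_c$. On a torus, the first law should persist until $\beta_c-\beta$ is of order $N^{-1/3}$; see~\cite{AKL}. Analogous laws are known for spread-out percolation and ferromagnets~\cite{HS,Sak,DMPS}. Their proofs use correlation inequalities that are unavailable for spin glasses.

For the Sherrington--Kirkpatrick (SK) model, the approach to criticality is understood. Aizenman, Lebowitz and Ruelle~\cite{ALR} treated fixed $\beta<1$. Talagrand~\cite[Section 11.7]{Tal2} controlled the overlap for $1-\beta\ge cN^{-1/3}$, and Dey and Kang~\cite{DK} obtained the free energy fluctuations in that range. Du and Huang~\cite{DH} reached $\beta=1$.

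Less is known at finite range. In the Kac limit $W\to\infty$, Fr\"ohlich and Zegarli\'nski~\cite{FZ} studied high temperatures, and Franz and Toninelli~\cite{FT} related the free energy and the overlap on scale $W$ to those of the SK model at all temperatures. Recently, Aronow, Lopatto, Marinari and Parisi~\cite{ALMP} identified the local overlap law of the EA model in a Gaussian field as $d\to\infty$. They also showed that the susceptibility exceeds every power of $d$ when replica symmetry is broken. These results concern fixed temperatures. We know of no earlier proof of the critical laws on scales much larger than the range.

We prove them on every scale polynomial in $W$. The corresponding regime for random band matrices, $d\ge8$ and $W\ge L^{1/K}$, was treated by Yang, Yau and Yin~\cite{YYY}.

\subsection{Main Results}
Let $S_\tau(x)=\sum_{j\ge1}(1-\tau)^jD^{*j}(x)$, $x\in\Z^d$, be the Green function of the killed random walk.

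\begin{thm}\label{thm}
Fix $d\ge8$ and $K\ge2$. For all large $W$ there is a number $\beta_c$, depending on $D$ and $K$ but not on $L$, with
\begin{equation}\label{eq:bc}
\beta_c^2=1+\sum_{j\ge1}(2j-1)D^{*j}(0)+O(W^{1-2d}),
\end{equation}
such that the following hold whenever $\tau_0:=\beta_c^2-\beta^2\in[0,1/4]$.

\textsc{I.} If $L\ge W^{d(K+1)}$ and $0<|x|\le W^K$, then
\begin{equation}\label{eq:G}
|G(x)-S_{\tau_0}(x)|\le\frac{W^{-1/4}}{W^2(W+|x|)^{d-2}}.
\end{equation}

\textsc{II.} If $L\le W^K$ and $N\tau_0^3\ge1$, then
\begin{equation}\label{eq:chi}
\tau_0\chi=1+O\big(W^{-1/4}+(N\tau_0^3)^{-1/2}\big).
\end{equation}
If also $\tau_0\le(W/L)^2$ and $N\tau_0^3\to\infty$, then $\sqrt{N\tau_0}\,R$ converges in distribution to a standard Gaussian.
\end{thm}

For $W\le|x|\le W\tau_0^{-1/2}$, the function $S_{\tau_0}(x)$ has order $W^{-2}|x|^{2-d}$, so the relative error in~\eqref{eq:G} is $O(W^{-1/4})$. Part I includes $\beta=\beta_c$ and passes to any infinite-volume limit.

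\begin{cor}
Let $W^4\le L\le W^K$. At the mean-field critical point $\beta=1$ we have $\chi\asymp W^d$. At $\beta^2=\beta_c^2-cN^{-1/3}$, with $c$ a large constant, we have $\E R^2\asymp N^{-2/3}$.
\end{cor}

\begin{remark}
The theorem does not cover $|x|\to\infty$ at fixed $W$, so the full conjecture of~\cite{HLC} remains open. We make no claim for $\beta>\beta_c$. The restriction $d\ge8$ arises because we control large overlaps by the quartic replica coupling, whose special role in dimension eight is known in physics~\cite{FSo}. Nonrigorous $1/d$ expansions analogous to~\eqref{eq:bc} appear in~\cite{FSi}.
\end{remark}

The proof transports the single-site cavity equation to large scales along Polchinski's flow~\cite{Pol}, in a stochastic form related to that of~\cite{BBD}. At each scale, the signs of the cubic and quartic terms bound the overlap. The next three subsections set up these tools.

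We use the following conventions. Implicit constants may depend on $d,c_0,K$, on moment orders and on numbers of replicas, all fixed as $W\to\infty$. We write $X\prec a$, or $X=O_\prec(a)$, if $\|X\|_r\lesssim W^\gamma a$ for all fixed $r\ge1$ and $\gamma>0$. For a field, this refers to each entry. The construction involves two large integers $p,M$. A quantity is \emph{negligible} if it is $O_\prec(W^{-Q})$, where $Q\to\infty$ as $p,M\to\infty$. We take $p,M$ large in terms of $d,K$. Set
\[
\eps=W^{-d},\quad\delta=\frac1{100d},\quad T=W^{d(K+1)},\quad\bt=1+t,\quad\ell_t=W\bt^{1/2},\quad\nu_t^2=\eps\bt^{1-d/2}=W^{-2}\ell_t^{2-d}.
\]
Define $t_*$ by $\bt_*=\min\{T,W^{-2\delta}(L/W)^2\}$. Note that $\nu_t^2\le\eps\bt^{-3}$, and that $\ell_t\le W^{-\delta}L$ for $t\le t_*$.

\subsection{Smoothed overlap fields}
We identify kernels on $\Z^d$ with convolution operators, which act on $\Lambda$ by periodization. For a parameter $\tau\in[0,1/2]$, put $z=1-\tau$ and
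\[
A=1-zD,\qquad\theta_t=e^{-(tA)^p},\qquad\sC_t=p(tA)^{p-1}\theta_tD,\qquad\Gamma_t=\int_0^t\sC_s\,ds=\frac{(1-\theta_t)D}{A}.
\]
Independently for each pair $a<b$, and independently of the spins, take a centered Gaussian field $\xi_0^{ab}$ with covariance $D$ and a standard Brownian motion $B^{ab}$ in $\mathbb R^\Lambda$. Define
\[
\phi_0=\beta Dq+\xi_0,\qquad d\phi_t=-pt^{p-1}A^p\phi_t\,dt+\sC_t^{1/2}dB_t,\qquad Y=\beta q-z\phi_0 .
\]
Then $\phi_t=\beta\theta_tDq+\xi_t$, where $\xi_t$ has covariance $\theta_t^2D+\theta_t\Gamma_t$, and its covariance with $\xi_0$ is $\theta_tD$. Hence $A\phi_t-\theta_tDY=A\xi_t+z\theta_tD\xi_0$ has covariance $\theta_tD$ with $\xi_t$. For a polynomial $F$ in $q$ and $\phi_t$, Gaussian integration by parts gives
\begin{equation}\label{eq:ibp}
\E[(A\phi_t-\theta_tDY)F]=\E[\theta_tD\nabla F],
\end{equation}
where $\nabla$ is the gradient in $\phi_t$. The same covariances show that, with $J_t=1+z\Gamma_t$,
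\begin{equation}\label{eq:rec}
z\phi_t+J_tY-\beta q=z(\xi_t-J_t\xi_0)\quad\text{is centered and independent of }(q,\phi_t).
\end{equation}

For a kernel $f$, let $|f|_t=\sum_x|f(x)|(1+|x|/\ell_t)^\kappa$. Every bound in this norm is asserted for all fixed $\kappa$. Let $P_\lambda$ have symbol $\omega(k/\lambda)$, where $\omega$ is smooth and even, $0\le\omega\le1$, $\omega=1$ on $|k|\le1$ and $\omega=0$ on $|k|\ge2$. We use $W^{-O(1)}\le\lambda\lesssim1/W$, and also $P_0=0$.

\begin{lem}\label{lem:ker}
Let $g$ be a Schwartz function on $[0,\infty)$ and $t\le W^{O(1)}$.
\begin{enumerate}
\item[(a)] $|g(tA)|_t\lesssim(1+\tau t)^{-j}$ for every $j$, and $\sup_x|Dg(tA)(x)|\lesssim\eps\bt^{-d/2}$. Second differences of $g(tA)$ with steps at most $W$ have $|\cdot|_t$ norm $O(1/\bt)$.
\item[(b)] If $tW^2\lambda^2\ge W^\delta$, then $(1-P_\lambda)\theta_t$ and $(1-P_\lambda)e^{-t(1-D)}$ are negligible in $\ell^1$. If $u=(\tau+W^2\lambda^2)^{-1}\le W^{O(1)}$, then $|(1-P_\lambda)A^{-1}|_u\prec u$.
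\end{enumerate}
Moreover, for $s\le t\le t_*$:
\begin{enumerate}
\item[(c)] $\phi_s\prec a$ implies $\phi_t\prec a+\nu_t$. If $\tau\bt\ge W^\delta$, then $\phi_t$ is negligible.
\item[(d)] If $t(\tau+W^2\lambda^2)\lesssim W^{-\delta}$, then $P_\lambda\sC_s$ (in $\ell^1$) and $P_\lambda(\phi_t-\phi_s)$ are negligible.
\item[(e)] If $\phi_t\prec a$ with $a\ge\nu_t$, then for $j=1,2$ its $j$th differences with step $y$ are $O_\prec\big((W^\delta(W+|y|)/\ell_t)^ja\big)$.
\end{enumerate}
\end{lem}

\subsection{Replica polynomials and the flow equation}
Let $X[n]$, $n\ge n_0$, be polynomials in the variables $q^{ab}(x),\phi_t^{ab}(x)$ with $a<b\le n$. Call this family \emph{admissible} if it is symmetric in all but a fixed set of replicas, each coefficient is a polynomial in $n$, and all degrees are bounded. Admissibility is preserved by products, derivatives, Gaussian averages and sums over a replica index.

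By exchangeability, $\E X[n]$ is a polynomial in $n$. We denote its value at zero by $\E_0X$. For instance, $\E_0\sum_{c=3}^nX^{12c}=-2\E X^{123}$. If $X$ does not depend on $n$, then $\E_0X=\E X$. Multiples of $n$ are annihilated by $\E_0$. Lagrange interpolation gives
\[
|\E_0X|\lesssim\max_{n_0\le n\le n_1}|\E X[n]|
\]
for a fixed $n_1$. All estimates can therefore be made at fixed positive integers $n$, and $\|X\|_r$ denotes the maximum over such a range.

Write $v(\phi)=\log2^{-n}\sum_{\sigma\in\{\pm1\}^n}\exp\big(\sum_{a<b}\phi^{ab}\sigma^a\sigma^b\big)$, and let $v_m$ be its Taylor term of degree $m$. Computing cumulants gives
\begin{equation}\label{eq:v}
\partial_{12}v_2=\phi^{12},\qquad\partial_{12}v_3=\sum_c\phi^{1c}\phi^{c2},\qquad\partial_{12}v_4=\sum_{c\ne c'}\phi^{1c}\phi^{cc'}\phi^{c'2}-\frac13(\phi^{12})^3,
\end{equation}
where $c,c'\ge3$. Under $\E_0$, the two sums have multiplicities $-2$ and $6$.

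We define translation invariant polynomials $V_t^{m,l}$ on $\Z^d$, homogeneous of degree $m\ge2$, for all $l\ge0$ such that the \emph{order} $m-2+2l$ lies in $[1,M]$. The nonzero initial values are
\[
V_0^{m,0}=\beta^m\sum_xv_m(\phi(x))\quad(m\ge3),\qquad V_0^{2,l}=\tfrac12\mu_l(\phi,\phi)\quad(l\ge1).
\]
The scalar product runs over sites and pairs $a<b$. With $\Delta_t=(\nabla,\sC_t\nabla)$, let $\partial_tV_t^{m,l}=\cL_t^{m,l}+\cT_t^{m,l}$, where the loop and tree terms are
\[
\cL_t^{m,l}=\frac12\Delta_tV_t^{m+2,l-1},\qquad
\cT_t^{m,l}=\frac12\sum_{\substack{m'+m''=m+2\\ l'+l''=l}}\big(\nabla V_t^{m',l'},\sC_t\nabla V_t^{m'',l''}\big),
\]
and $\cL^{m,0}=0$. This system is solved by integration, in increasing order and then in increasing $l$.

The flow preserves invariance under $x\mapsto-x$, under permutations of replicas, and under $\phi^{ab}\mapsto s_as_b\phi^{ab}$ for signs $s_a$. Consequently no linear terms arise, all cubic monomials are triangles in the replica labels, and $V_t^{2,l}=\frac12(\phi,\Pi_t^l\phi)$ for an even kernel $\Pi_t^l$. We choose $\mu_l$ so that $\hat\Pi_T^l(0)=0$. Then each $\mu_l$ is a polynomial in $n$ and $\beta$, and $V_t=\sum V_t^{m,l}$ is admissible. Put $\Pi_t=\sum_l\Pi_t^l$, and let $\mu(\beta,\tau)$ be the value of $\sum_l\mu_l$ at $n=0$.

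For a homogeneous polynomial with symmetric coefficients $V(x_1,\dots,x_m)$, let $|V|_t$ be the sum of their absolute values with $x_1=0$, weighted by $(1+\operatorname{diam}\{x_i\}/\ell_t)^\kappa$.

\begin{lem}\label{lem:flow}
Uniformly for $t\le T$, $\beta\in[1/2,2]$ and $\tau\in[0,1/2]$,
\begin{gather}
|V_t^{m,l}|_t\prec\eps^l\bt^{m-3}\ \ (m\ge3),\qquad|\cT_t^{m,l}|_t\prec\eps^l\bt^{m-4},\qquad|\cL_t^{m,l}|_t\prec\eps^l\bt^{m-1-d/2},\label{eq:V}\\
|(1+|x|/W)^2\Pi_t^l|_t\prec\eps^l,\qquad\hat\Pi_t^l(0)\prec\eps^l\bt^{2-d/2},\qquad|\Pi_t^lg(tA)|_t\prec\eps^l/\bt,\label{eq:Pi}
\end{gather}
for any Schwartz function $g$. Also $\mu,\partial_\beta\mu,\partial_\tau\mu\prec\eps$, and $\mu(1,0)=\sum_{j\ge1}(2j-1)D^{*j}(0)+O_\prec(\eps^2)$.
\end{lem}

\subsection{The cavity equation on large scales}
From now on we assume
\begin{equation}\label{eq:tune}
\beta^2=1-\tau+\mu(\beta,\tau),\qquad 1/2\le\beta^2\le1+\eps^{1/2}.
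\end{equation}
Identity~\eqref{eq:ibp} becomes a closed equation once $Y$ is replaced by $\nabla V_t(\phi_t)$. Our main estimate justifies this replacement.

\begin{prop}\label{prop}
Let $t\le t_*$ and $Z_t=Y-\nabla V_t(\phi_t)$.

\textsc{I.} For every fixed $r>1$ and every admissible polynomial $F$ in $\phi_t$,
\[
|\E_0[Z_t^{12}(x)F]|\le(\text{negligible})\cdot\|F\|_r .
\]
The same holds for $F=q^{12}(y)$ if $|x-y|\ge W^\delta\ell_t/2$, or if $t=0$ and $y\ne x$.

\textsc{II.} We have
\begin{equation}\label{eq:ap}
\phi_s\prec W^{-1/2}/\bs\qquad\text{for all }s\le t.
\end{equation}
\end{prop}

\begin{cor}\label{cor:high}
Let $t\le t_*$ and $\bt(\tau+W^2\lambda^2)\gtrsim W^{-1/4}$. If $\lambda=0$, assume also that $\tau\ge(W/L)^2$. Then $(1-P_\lambda)\phi_t\prec\nu_t$.
\end{cor}

We also need the sign of the cubic term. For the SK model, the case $j=1$ of the first inequality below is used in~\cite[Lemma 2.5]{DK}.

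\begin{lem}\label{lem:pos}
Let $u^{ab}=\sum_x\rho_xq^{ab}(x)$ and $U^{ab}=\sum_x\rho'_xq^{ab}(x)$, where $\rho,\rho'$ have bounded $\ell^1$ norms and $\rho\ge0$. Obtain $(\psi^{ab},\varphi^{ab})$ from $(u^{ab},U^{ab})$ by adding centered Gaussian vectors of bounded variance, i.i.d.\ over pairs and independent of the spins. If $\varphi\prec W^{-1/2}$ and $j$ is odd, then
\[
I:=\E[(\psi^{12})^j\varphi^{13}\varphi^{32}]\ge0,\qquad
|\E[(\psi^{12})^j\varphi^{13}\varphi^{34}\varphi^{42}]|\le W^{-1/4}I+O(W^{-\infty}).
\]
\end{lem}

\section{Proofs}
We first deduce the theorem from the statements above, and then prove those statements.

\subsection{Proof of Theorem~\ref{thm}}
By Lemma~\ref{lem:flow}, the equation $\beta^2=1+\mu(\beta,0)$ has a unique root $\beta_c\in[1/2,2]$, and this root satisfies~\eqref{eq:bc}. The derivative bounds on $\mu$ show that for each $\tau_0\in[0,1/4]$, equation~\eqref{eq:tune} has a solution $\tau=\tau_0(1+O_\prec(\eps))$.

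\emph{The two-point function.} Assume one of the following:
\[
\text{(A) }L\ge T;\qquad\text{(B) }L\le W^K\text{ and }\tau\ge W^{6\delta}(W/L)^2 .
\]
In case (A), $\phi_{t_*}\prec1/T$ by~\eqref{eq:ap}. In case (B), $\phi_{t_*}$ is negligible by Lemma~\ref{lem:ker}(c).

Given $t\le t_*$, take $\lambda=W^{-1/8}/\ell_t$ if $\tau\bt\le W^{-1/4}$, and $\lambda=0$ otherwise. Let $\bt'=\min\{W^{1/8}\bt,\bt_*\}$. Corollary~\ref{cor:high} gives $(1-P_\lambda)\phi_t\prec\nu_t$, and $P_{2\lambda}(\phi_t-\phi_{t'})$ is negligible by Lemma~\ref{lem:ker}(d). We reach $t_*$ after boundedly many steps $t\mapsto t'$. Therefore
\begin{equation}\label{eq:sharp}
\phi_t\prec\nu_t,\qquad P_{2\lambda}\phi_t\prec W^{-3/16}\nu_t\qquad\text{for }\bt\le\min\{W^{2K-1},\bt_*\}.
\end{equation}

Let $0<|x|\le\min\{W^K,L/2\}$, and choose $t$ so that $\ell_t=\max\{W,W^{-\delta}|x|\}$. Put $\tilde q=z\phi_t+J_t\nabla V_t(\phi_t)$. All fields in this argument carry the label $12$. Since $|J_t|_t\lesssim\bt$, formula~\eqref{eq:rec} and Proposition~\ref{prop}.I, each used twice, give
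\begin{equation}\label{eq:qq}
\beta^2G(x)=\beta\E_0[q(0)\tilde q(x)]=\E_0[\tilde q(0)\tilde q(x)]
\end{equation}
up to negligible errors. By~\eqref{eq:Pi}, evenness of $\Pi_t$ and Lemma~\ref{lem:ker}(e), we have $\Pi_t\phi_t\prec\eps W^{2\delta}\nu_t/\bt$. The other terms of $\nabla V_t(\phi_t)$ are $O_\prec(\nu_t^2)$. Thus $\nabla V_t(\phi_t)\prec\eps^{1/2}\nu_t/\bt$, and
\[
\beta^2G(x)=z^2\Phi(x)+O_\prec(\eps^{1/2}\nu_t^2),\qquad\text{where }\Phi(x)=\E[\phi_t(0)\phi_t(x)].
\]
Apply $(1-P_\lambda)A^{-1}$ to~\eqref{eq:ibp} with $F=\phi_t(0)$. This gives
\[
(1-P_\lambda)\Phi=(1-P_\lambda)A^{-1}\theta_tD+O_\prec(W^{1/4}\eps^{1/2}\nu_t^2).
\]
Also $P_\lambda\Phi(x)=\E[P_\lambda\phi_t(x)\,P_{2\lambda}\phi_t(0)]\prec W^{-3/8}\nu_t^2$ by~\eqref{eq:sharp}.

By Lemma~\ref{lem:ker}(a,b), the kernel $(1-P_\lambda)A^{-1}\theta_tD$ decays on a scale $O(W^{-\delta}L)$, so we may evaluate it on $\Z^d$. There,
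\[
|P_\lambda A^{-1}\theta_tD(x)|\lesssim W^{-2}\lambda^{d-2}\le W^{-3/4}\nu_t^2,\qquad A^{-1}\theta_tD=S_\tau/z-\Gamma_t .
\]
The value $\Gamma_t(x)$ is negligible by our choice of $t$. In particular $S_\tau(x)\lesssim\nu_t^2$, by~\eqref{eq:four} below. Since $z/\beta^2=1+O_\prec(\eps)$, we conclude that
\begin{equation}\label{eq:G2}
|G(x)-S_\tau(x)|\lesssim W^{-1/3}W^{-2}(W+|x|)^{2-d}.
\end{equation}
Finally, $\tau|\partial_\tau S_\tau|\lesssim S_0$, so we may replace $\tau$ by $\tau_0$. This proves~\eqref{eq:G}.

\emph{The susceptibility in case (B).} If $|x|\ge W^{1+2\delta}\tau^{-1/2}$, then $\phi_t$ is negligible, and so is $G(x)$ by~\eqref{eq:qq}. The total mass of $S_\tau$ at these distances is also negligible. Sum~\eqref{eq:G2} over the remaining $x\ne0$, and use $G(0)=1$ and $\sum_xS_\tau(x)=z/\tau$. We obtain $\tau\chi=1+O(W^{4\delta-1/3})$, which implies~\eqref{eq:chi}.

\emph{The susceptibility near the critical window.} It remains to treat $L\le W^K$ and $N^{-1/3}\lesssim\tau\le W^{6\delta}(W/L)^2$. Take $\bs=W^{-8\delta}(L/W)^2$, so that $\tau s\le W^{-2\delta}$. Since $L^2\le N^{1/3}$,
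\begin{equation}\label{eq:small}
\eps\bs^{2-d/2}=\bs^2\ell_s^{-d}\lesssim W^{-3}\tau,\qquad\nu_s^2=\bs\ell_s^{-d}\lesssim W^{-3/2}(\tau/N)^{1/2}.
\end{equation}
Let $\varphi=P_{1/L}\phi_s$ be the spatial average of $\phi_s$. By Corollary~\ref{cor:high}, $\phi_s-\varphi\prec\nu_s$. Terms linear in $\phi_s-\varphi$ have spatial average zero. Hence the average of $\nabla V_s(\phi_s)$ equals $\nabla V_s(\varphi)+O_\prec(\nu_s^2)$.

On constant fields, each tree term contains the negligible factor $\hat\sC_u(0)$, $u\le s$. Thus~\eqref{eq:V} gives
\[
(\nabla V_s(\varphi))^{12}=\hat\Pi_s(0)\varphi^{12}+w\,\partial_{12}v_3(\varphi)+\beta^4\partial_{12}v_4(\varphi)+\mathcal R+\text{negligible},
\]
where $w=\beta^3+O_\prec(\eps)$. The polynomial $\mathcal R$ has coefficients $O_\prec(\eps)$ in degree three and $O_\prec(\bs^{i-3})$ in each degree $i\ge4$. By~\eqref{eq:ap}, $|\mathcal R|\le W^{-1/4}\sum_{a<b}|\varphi^{ab}|^3$ outside an event of probability $O(W^{-\infty})$.

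Average~\eqref{eq:ibp} over space with $F=(\varphi^{12})^j$, and put $X=\sqrt{N\tau}\,\varphi^{12}$. Proposition~\ref{prop}.I and~\eqref{eq:small} give
\begin{equation}\label{eq:mom}
(1+O(W^{-1}))\E X^{j+1}=j\E X^{j-1}+\frac{(N\tau)^{(j+1)/2}}\tau\,\mathcal N_j+O(W^{-1}\|X\|_{j+1}^j),
\end{equation}
where $\mathcal N_j=\E_0[(w\partial_{12}v_3+\beta^4\partial_{12}v_4+\mathcal R)F]$.

For odd $j$ we have $\mathcal N_j\le O(W^{-\infty})$. Indeed, the two replica sums in~\eqref{eq:v} together contribute at most this amount by Lemma~\ref{lem:pos}, and the term $-\beta^4\E(\varphi^{12})^{j+3}/3$ absorbs $\mathcal R$ by H\"older's inequality. Hence all moments of $X$ are bounded. It follows that $|\mathcal N_j|\lesssim(N\tau)^{-(j+2)/2}$, and~\eqref{eq:mom} becomes
\[
\E X^{j+1}=j\E X^{j-1}+O\big(W^{-1}+(N\tau^3)^{-1/2}\big).
\]
Odd moments of $X$ vanish by symmetry. Up to negligible errors, $X$ is $\beta\sqrt{N\tau}R$ plus an independent Gaussian of variance $\tau\le W^{-1}$. The case $j=1$ proves~\eqref{eq:chi}, and the method of moments gives the Gaussian limit.\qed

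\subsection{Ingredients for the proof of Proposition~\ref{prop}}
The assumptions on $D$ give $1-\hat D(k)\asymp\min\{W^2|k|^2,1\}$. Splitting at $|k|=1/W$ and using $N^{-1}\sum_k\hat D=D(0)$, we find for $\ell_t\le L$ that
\begin{equation}\label{eq:four}
\frac1N\sum_k\hat D\hat\theta_t\lesssim\eps\bt^{-d/2},\qquad\frac1N\sum_{k\ne0}\frac{\hat D\hat\theta_t}{\hat A}\lesssim\nu_t^2 .
\end{equation}
The same bounds hold for the corresponding integrals on $\Z^d$, and with $|g(t\hat A)|$ in place of $\hat\theta_t$.

\begin{proof}[Proof of Lemma~\ref{lem:ker}]
(a) Since $|\nabla\hat D|\lesssim W(1-\hat D)^{1/2}$ and $|\partial^\alpha\hat D|\lesssim W^{|\alpha|}$, we have $|\partial^\alpha g(t\hat A)|\lesssim\ell_t^{|\alpha|}(1+t\hat A)^{-j}$. On $|k|\ge1/W$, each term of $\partial^\alpha(g(t\hat A)-g(t))$ also contains a factor $\partial^{\alpha'}\hat D$, whose $L^2$ norm is $O(W^{|\alpha'|-d/2})$. Therefore
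\[
\|\partial^\alpha(g(t\hat A)-g(t))\|_{L^2}\lesssim\ell_t^{|\alpha|-d/2}(1+\tau t)^{-j}.
\]
Plancherel's identity and Cauchy--Schwarz give the weighted bound. A difference with step $|y|\le W$ inserts the factor $e^{ik\cdot y}-1$. This factor is $O(\hat A^{1/2})$ and has derivatives $O(W^{|\alpha|})$, so it gains $\bt^{-1/2}$. The sup bound follows from~\eqref{eq:four}.

(b) On the support of $1-\omega(k/\lambda)$ we have $\hat A\gtrsim1/u$ and $1-\hat D\gtrsim W^2\lambda^2$. So the first two symbols and all their derivatives are $O(W^{-\infty})$. Write $A^{-1}=\int_0^\infty e^{-sA}ds$. Use (a) for $s\le W^\gamma u$, and the same symbol estimate for larger $s$.

(c) We have $\phi_t=\theta_u\phi_s+\zeta$, where $u^p=t^p-s^p$ and $\zeta$ is Gaussian. Its variance is at most that of $\xi_t$, which is $O(\nu_t^2)$ by~\eqref{eq:four}. If $\tau\bt\ge W^\delta$, both $\theta_t$ and the variance of $\xi_t$ are negligible.

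(d) The kernel $P_\lambda$ has bounded $\ell^1$ norm, and each difference with step $y$ gains a factor $O(\lambda|y|)$. As $D$ is even, $A^jP_\lambda$ has $\ell^1$ norm $O((\tau+W^2\lambda^2)^j)$. Apply this to $\sC_s$ and to the equation defining $\phi$.

(e) This is trivial for $t\le W^{2\delta}$. Otherwise, by (b), $\phi_t=P_\lambda\phi_t$ up to a negligible error, with $\lambda=W^\delta/\ell_t$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:flow}]
We use induction in the order of construction. Factor $\sC_t=Dg_1(tA)g_2(tA)$ with Schwartz functions $g_i$, and attach one $g_i$ to each factor of a tree term. By the first bound in~\eqref{eq:V} or the last bound in~\eqref{eq:Pi}, a factor with indices $(m',l')$ then has norm $O_\prec(\eps^{l'}\bt^{m'-3})$. The weights are submultiplicative, so the tree bound follows. The loop bound follows from $\sup|\sC_t|\lesssim\eps\bt^{-d/2}$.

In particular, $|\partial_tV_t^{m,l}|_t\prec\eps^l\bt^{m-4}$. Integrating from $0$ proves the bound on $V_t^{m,l}$ for $m\ge3$, because $\log T\prec1$.

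For $m=2$, the tree term at $k=0$ is a sum of terms $\hat\sC_t(0)\hat\Pi_t^{l'}(0)\hat\Pi_t^{l''}(0)\prec\eps^l\bt^{4-d}$. So $\partial_t\hat\Pi_t^l(0)\prec\eps^l\bt^{1-d/2}$. Integrating back from $T$ gives the middle bound in~\eqref{eq:Pi}, and also $\mu_l\prec\eps^l$. Next,
\[
|(1+|x|/W)^2\Pi_t^l|_t\prec|\mu_l|+\int_0^t\bs\cdot\eps^l\bs^{-2}\,ds\prec\eps^l.
\]
Since $\Pi_t^l$ is even, $\Pi_t^l-\hat\Pi_t^l(0)$ is a combination of second differences. Split these into steps of length at most $W$ and use Lemma~\ref{lem:ker}(a). This gives the last bound in~\eqref{eq:Pi} and closes the induction.

As $\mu$ is a polynomial of bounded degree in $\beta$, we get $\partial_\beta\mu\prec\eps$. Also $\partial_\tau\sC_t=tD^2g_1(tA)g_2(tA)$ for suitable Schwartz functions. Differentiate the system in $\tau$ and repeat the induction. The bounds~\eqref{eq:V} and the outer bounds in~\eqref{eq:Pi} acquire one factor $\bt$, while $\partial_\tau\hat\Pi_t^l(0)\prec\int_t^T\eps^l\bs^{-1}ds\prec\eps^l$. Thus $\partial_\tau\mu\prec\eps$.

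Finally, let $\beta=1$ and $\tau=0$. Then $V_t^{3,0}=V_0^{3,0}$ and $V_t^{4,0}=V_0^{4,0}+\frac12(\nabla V_0^{3,0},\Gamma_t\nabla V_0^{3,0})$. By~\eqref{eq:v},
\[
\partial_t\Pi_t^1(x)=-\sC_t(0)1_{x=0}+2(n-2)\Gamma_t(x)\sC_t(x).
\]
At $n=0$ this gives $\mu_1=\Gamma_T(0)+2\sum_x\Gamma_T(x)^2$. By Fourier transform, replacing $\Gamma_T$ with $\sum_{j\ge1}D^{*j}$ costs $O(\eps T^{2-d/2})=O(\eps^2)$. This yields the stated series.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pos}]
Averaging over the Gaussians replaces $\varphi$ by $U$, and $\psi^j$ by a polynomial $f(u)$ with nonnegative coefficients. Regard $f(u)$ and $U$ as symmetric integral operators on $L^2$ of the Gibbs measure. The first is positive semidefinite by the Schur product theorem. The two expectations are $\E\operatorname{tr}(f(u)U^2)$ and $\E\operatorname{tr}(f(u)U^3)$, with operator powers. We have
\[
|\operatorname{tr}(f(u)U^3)|\le\|U\|_{\rm op}\operatorname{tr}(f(u)U^2),\qquad\|U\|_{\rm op}\le\la(U^{12})^2\ra^{1/2}\prec W^{-1/2}.
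\]
Markov's inequality completes the proof.
\end{proof}

Fix a site $y$ and set $h^{ab}(y)=\beta^2\sum_{x\ne y}D(y-x)q^{ab}(x)$. Let $\E^{y,u}$ refer to the model in which the couplings at $y$ are multiplied by $\sqrt u$, $u\in[0,1]$. Put $U=\sum_{a<b\le n}h^{ab}(y)q^{ab}(y)$. The cavity derivative formula~\cite[(1.90)]{Tal1} reads
\begin{equation}\label{eq:cav}
\partial_u\E_0^{y,u}X=\E_0^{y,u}[XU].
\end{equation}
Indeed, for a function of $k$ replicas, the multiplicities $n-k$ and $\binom{n-k}2$ take at $n=0$ the values $-k$ and $k(k+1)/2$ that appear in that formula. The identity extends to admissible families by linearity and exchangeability. Since $|h|\le2$, Gronwall's inequality gives, as in~\cite[Corollary 2.1]{DK},
\begin{equation}\label{eq:comp}
\E^{y,u}X\asymp\E X\qquad\text{for $X\ge0$ depending on boundedly many replicas}.
\end{equation}

The next lemma starts the induction on scales.

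\begin{lem}\label{lem:init}
We have $h\prec\eps^{1/4}$ and $\phi_0\prec\eps^{1/4}$.
\end{lem}
\begin{proof}
Let $F=\sum_i\Psi_i(\sigma^1)\Psi_i(\sigma^2)$, where each $\Psi_i$ is odd under the global flip and does not involve $\sigma_y$. Dropping the label $12$, we claim that for a constant $c>0$,
\begin{equation}\label{eq:BL}
\E[Fq(y)]\le\E[Fh(y)]-c\,\E^{y,0}[Fh(y)^3],\qquad\E^{y,0}[Fh(y)^3]\ge0.
\end{equation}
It suffices to treat one function $\Psi$, with the couplings not incident to $y$ fixed. Let $\la\cdot\ra_0$ be the Gibbs average without $y$. Put $X=(\beta\sqrt{D(y-x)}\sigma_x)_{x\ne y}$, so that $b=X\cdot X\le2$ is constant. Define
\[
Z(g)=\la e^{g\cdot X}\ra_0,\qquad f(g)=\la\Psi e^{g\cdot X}\ra_0 .
\]
Flip symmetry shows that $Z$ is even and $f$ is odd, and that $\la\Psi\sigma_y\ra=f/Z$ and $\la\Psi X\ra=\nabla f/Z$. Let $\gamma$ be the standard Gaussian measure. The first two expectations in~\eqref{eq:BL} are thus $\int f^2Z^{-2}d\gamma$ and $\int\|\nabla f\|^2Z^{-2}d\gamma$.

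The probability measure $\pi\propto Z^{-2}\gamma$ is even, and its potential has Hessian at least the identity. By the Brascamp--Lieb inequality~\cite{BL}, it satisfies the Poincar\'e inequality with constant one. We refine this by the Bochner argument of~\cite{CFM}. Since $\pi f=0$, we can solve $\mathcal Gu=f$, where $\mathcal G\ge0$ is the diffusion operator of $\pi$. Then
\[
\pi f^2=\pi(\nabla u\cdot\nabla f),\qquad
\pi f^2\ge\pi\|\nabla^2u\|_{\rm HS}^2+\pi\|\nabla u\|^2\ge\|\pi\nabla u\|^2+2\operatorname{Var}_\pi(\nabla u).
\]
Subtract the inequality from twice the identity and complete squares. We obtain
\[
\pi f^2\le\pi\|\nabla f\|^2-\tfrac12\operatorname{Var}_\pi(\nabla f).
\]
Let $f_2$ be the projection of $\nabla f$ on the second Wiener chaos of $\gamma$. Directly,
\[
\|f_2\|_{L^2(\gamma)}^2=\tfrac12e^b\la Fh(y)^3\ra_0 .
\]
Hypercontractivity and $\|Z\|_{L^4(\gamma)}\lesssim1$ give $\|f_2Z\|_{L^2(\gamma)}\lesssim\|f_2\|_{L^2(\gamma)}$. Consequently,
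\[
\|f_2\|_{L^2(\gamma)}^2=\int f_2\cdot(\nabla f-\pi\nabla f)\,d\gamma\lesssim\|f_2\|_{L^2(\gamma)}\,\|(\nabla f-\pi\nabla f)/Z\|_{L^2(\gamma)}.
\]
The last three displays prove~\eqref{eq:BL}. Note that $c$ may be decreased.

Now let $j$ be odd and $y\ne0$. Apply~\eqref{eq:BL} to $F=(h(0)-\beta^2D(y)q(y))^j$, and write $a=\|h(0)\|_{j+3}$. By~\eqref{eq:comp}, replacing $F$ by $h(0)^j$ costs $O(\eps(a+\eps)^{j-1})$ in each term. Define
\[
\Delta(u,v)=\frac{u^{j+1}+jv^{j+1}}{j+1}-uv^j\ge0 .
\]
For $|u|,|v|\le2$ we have $u^3v^j\ge\frac12v^{j+3}-C\Delta(u,v)$. This is clear if $|u-v|\le|v|/10$, and otherwise $\Delta(u,v)\gtrsim u^{j+1}+v^{j+1}$. With $\Delta=\Delta(h(y),h(0))$, translation invariance and~\eqref{eq:comp} give
\[
\E[h(y)h(0)^j]=\E h(0)^{j+1}-\E\Delta,\qquad\E^{y,0}[h(y)^3h(0)^j]\ge c'a^{j+3}-C'\E\Delta.
\]
Choose $c\le1/C'$, multiply~\eqref{eq:BL} by $\beta^2D(y)$, and sum over $y\ne0$. Since $\beta^2\le1+\eps^{1/2}$, we get
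\[
a^{j+3}\lesssim\eps^{1/2}a^{j+1}+\eps(a+\eps)^{j-1}.
\]
Thus $a\lesssim\eps^{1/4}$. Finally, $\phi_0=h/\beta+O_\prec(\eps^{1/2})$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop} part I}
We prove part I and Corollary~\ref{cor:high} at time $t$ assuming only that~\eqref{eq:ap} holds up to that time. This conditional form is used in the proof of part II.

\emph{Time zero.} Let $F$ be an admissible polynomial in the fields $\phi_s$, $s\ge0$, and in the $q(x)$ with $x\ne y$. We claim that
\begin{equation}\label{eq:zero}
|\E_0[Z_0^{ab}(y)F]|\prec\eps^{M/4}\|F\|_r\qquad(r>1).
\end{equation}
Averaging over the Brownian motions, we may suppose that $\phi_0$ is the only field in $F$. Let $\tilde v=\sum_{m\le M+2}v_m$. By~\eqref{eq:tune}, $Z_0(y)$ equals $\beta(q(y)-\nabla\tilde v(\beta\phi_0(y)))$ plus a multiple of $n$. Put $X=(q(y)-\nabla\tilde v(\beta\phi_0(y)))^{ab}F$. Taylor's formula and~\eqref{eq:cav} give, for some $u\in[0,1]$,
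\[
\E_0X=\E_0^{y,0}\Big[X\sum_{i\le M}\frac{U^i}{i!}\Big]+\frac{\E_0^{y,u}[XU^{M+1}]}{(M+1)!}.
\]
We bound both terms at a fixed positive integer $n$. By Lemma~\ref{lem:init}, \eqref{eq:comp} and H\"older's inequality, the second is $O_\prec(\eps^{M/4}\|F\|_r)$. In the first, we may replace the sum by $e^U$ and $\tilde v$ by $v$ at the same cost.

The resulting expectation vanishes exactly. Given the spins, $\phi_0$ has density
\[
\exp\big(\beta(\phi_0,q)-\tfrac12\beta^2(q,Dq)\big)
\]
with respect to the law of $\xi_0$. The factor $e^U$ cancels the part of the quadratic term that involves the spins at $y$. These spins are then weighted by $\exp(\beta\sum_{a<b}\phi_0^{ab}(y)q^{ab}(y))$, and under this weight $q(y)$ has mean $\nabla v(\beta\phi_0(y))$. This proves~\eqref{eq:zero}.

\emph{Propagation.} Let $F$ be a polynomial in $q$ and in the fields at times at least $t$. Put $F_s=\E[F\mid q,\phi_s]$ for $s\le t$, and let $f_s$ be an entry of $\nabla V_s$. It\^o's formula gives
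\[
\partial_s\E[f_s(\phi_s)F]=\E\Big[\big(\partial_sf_s+\tfrac12\Delta_sf_s-(ps^{p-1}A^p\phi_s,\nabla f_s)\big)F_s+(\nabla f_s,\sC_s\nabla F_s)\Big].
\]
Apply $p(sA)^{p-1}$ to~\eqref{eq:ibp}, with the entries of $F_s\nabla f_s$ as test functions. The terms containing $\nabla F_s$ cancel, leaving
\[
\partial_s\E[f_s(\phi_s)F]=\E\big[\big(\partial_sf_s-\tfrac12\Delta_sf_s-(Y,\sC_s\nabla f_s)\big)F\big].
\]
On the torus, modulo constants, $\partial_sV_s=\frac12\Delta_sV_s+\frac12(\nabla V_s,\sC_s\nabla V_s)-\mathcal E_s$. The error $\mathcal E_s$ has two parts. The first consists of tree terms of order larger than $M$. By the tree estimate of Lemma~\ref{lem:flow} and~\eqref{eq:ap}, their gradients at $\phi_s$ are
\[
O_\prec\big(\eps^l\bs^{m-4}(W^{-1/2}/\bs)^{m-1}\big)=O_\prec(W^{-M/2}).
\]
The second consists of loop contractions that wind around the torus. In each of them, either $\sC_s$ or the kernel of $V_s$ spans a distance at least $L/2\ge W^\delta\ell_s/2$. They are negligible by the weighted bounds. We have shown that
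\begin{equation}\label{eq:duh}
\E[Z_tF]=\E[Z_0F]+\int_0^t\E[(\mathcal K_sZ_s)F]\,ds+(\text{negligible})\cdot\|F\|_r,\qquad\mathcal K_s=\nabla^2V_s(\phi_s)\sC_s .
\end{equation}
For admissible $F$ every term is polynomial in $n$, so the same holds with $\E_0$.

Lemma~\ref{lem:flow} and~\eqref{eq:ap} give, for all fixed $r'$ and $\kappa$,
\begin{equation}\label{eq:hess}
\sum_y\|\mathcal K_s(x,y)\|_{r'}(1+|x-y|/\ell_s)^\kappa\prec W^{-1/2}/\bs .
\end{equation}
The integral of the right side over $[0,t]$ is $O_\prec(W^{-1/2})$. An entry of $\mathcal K_s$ times $F$ involves only fields at times at least $s$. We may therefore iterate~\eqref{eq:duh} $M$ times, introducing boundedly many replicas. Since $Z_s\prec1$, H\"older's inequality bounds the last remainder by $O_\prec(W^{-M/2}\|F\|_r)$. Every other term contains a chain of kernels $\mathcal K$ ending in $Z_0$, and is controlled by~\eqref{eq:zero} with an exponent between $1$ and $r$.

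If $F=q^{12}(y)$, the only exceptions are chains ending at $y$. For $|x-y|\ge W^\delta\ell_t/2$ these are negligible by~\eqref{eq:hess}. For $t=0$ and $x\ne y$ there are none.\qed

\begin{proof}[Proof of Corollary~\ref{cor:high}]
Let $\lambda'=\lambda/(2M+4)$, and suppose that $(1-P_{\lambda'})\phi_t\prec b$. In $\nabla V_t(\phi_t)$, split each field as $P_{\lambda'}\phi_t+(1-P_{\lambda'})\phi_t$. Terms containing only the first piece have frequencies $|k|\le\lambda$, so $1-P_\lambda$ annihilates them. By Lemma~\ref{lem:flow} and~\eqref{eq:ap}, the other terms are $O_\prec(W^{-1/2}b/\bt)$ after convolution with $\theta_t$. Lemma~\ref{lem:ker}(b) now gives
\[
(1-P_\lambda)A^{-1}\theta_tD\nabla V_t(\phi_t)\prec W^{-1/4}b.
\]
Let $X=(1-P_\lambda)\phi_t^{12}(0)$ and let $j$ be odd. Apply $(1-P_\lambda)A^{-1}$ to~\eqref{eq:ibp} with $F=X^j$. By part I and~\eqref{eq:four},
\[
\|X\|_{j+1}^{j+1}\prec(W^{-1/4}b+\nu_t)\|X\|_{j+1}^j+\nu_t^2\|X\|_{j+1}^{j-1}.
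\]
When $\lambda=0$, the mode $k=0$ adds at most $1/(N\tau)$ to the last coefficient. This is $O(\nu_t^2)$, because $L\ge\max\{\ell_t,W\tau^{-1/2}\}$. Hence $X\prec W^{-1/4}b+\nu_t$. Starting from $b=1$, boundedly many iterations prove the claim.
\end{proof}

\subsection{Proof of Proposition~\ref{prop} part II}
Put $a_s=1/(W\bs)$. We will show that
\begin{equation}\label{eq:goal}
\phi_s\prec a_s\qquad\text{for }\bs\le\min\big\{\bt_*,\max\{W,W^{-4\delta}/\tau\}\big\}.
\end{equation}
Lemma~\ref{lem:ker}(c) then gives $\phi_s\prec W^{5\delta}a_s$ for all $s\le t_*$, which implies~\eqref{eq:ap}.

For $\bs\le W$, the bound~\eqref{eq:goal} follows from Lemmas~\ref{lem:init} and~\ref{lem:ker}(c). We enlarge the range of $\bs$ by a factor $W^\delta$ at a time, so only boundedly many steps are needed. By Lemma~\ref{lem:ker}(c), it suffices to prove $\phi_s\prec a_s$ under the assumptions
\[
\bs\ge W,\qquad\tau\bs\le W^{-4\delta},\qquad\phi_u\prec W^\delta a_u\quad(u\le s).
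\]
Part I and Corollary~\ref{cor:high} are then available at time $s$. Write
\[
a=W^\delta a_s,\qquad t=W^{4\delta}s,\qquad\rho_0=e^{-t(1-D)},\qquad\rho=\rho_0D,\qquad\psi=\rho_0\phi_s.
\]
Both $\rho_0$ and $\rho$ are probability kernels on the scale $W^{2\delta}\ell_s$. By Lemma~\ref{lem:ker}(a) with $\tau=0$, the kernel $A^p\rho_0$ has $\ell^1$ norm $O((\tau+1/t)^p)$. Since $1-\theta_s=\int_0^spu^{p-1}A^p\theta_u\,du$, the kernel $\rho_0(1-\theta_s)$ is negligible. Thus the spin part of $\psi$ is $\beta\rho q$, up to a deterministic negligible bound.

Corollary~\ref{cor:high} with $\lambda=W^{-1/8}/\ell_s$ gives $\phi_s(y)-\phi_s(0)\prec W^{-1/8}a|y|/\ell_s+\nu_s$. Therefore
\begin{equation}\label{eq:flat}
\phi_s(y)-\psi(0)\prec W^{-1/8}a\,(W^{2\delta}+|y|/\ell_s).
\end{equation}

Fix an odd $j$, and let $F=\psi^{12}(0)^j$ and $X=\|\psi^{12}(0)\|_{j+3}$. Apply $\rho_0$ to~\eqref{eq:ibp}. By part I and~\eqref{eq:four},
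\begin{equation}\label{eq:main}
\E[(A\psi^{12})(0)F]=\sum_y\rho(y)\,\E_0[(\nabla V_s(\phi_s))^{12}(y)F]+O_\prec(a_s^3X^j+a_s^4X^{j-1}).
\end{equation}
We keep the quadratic part of $V_s$ whole. For $m\ge3$ we write $V_s^{m,l}=V_0^{m,l}+\int_0^s(\cT_u^{m,l}+\cL_u^{m,l})\,du$ and treat the three pieces separately.

\emph{The quadratic part.} Drop the label $12$ and set
\[
e(y)=\E[\psi(0)^j(\psi(0)-\psi(y))],\qquad\mathcal D=\sum_yD(y)e(y).
\]
The left side of~\eqref{eq:main} is $\tau\E\psi(0)^{j+1}+z\mathcal D$. With $\Psi=\operatorname{sgn}(\psi)|\psi|^{(j+1)/2}$, translation and reflection invariance give
\[
e(y)=\tfrac12\E[(\psi(0)^j-\psi(y)^j)(\psi(0)-\psi(y))]\asymp\E(\Psi(0)-\Psi(y))^2 .
\]
We have $1-\cos(k\cdot y)\lesssim(1+|y|/W)^2(1-\hat D(k))$. Integrating against the spectral measure of $\Psi$ yields $0\le e(y)\lesssim(1+|y|/W)^2\mathcal D$. By~\eqref{eq:Pi}, the quadratic part contributes
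\[
\E_0[(D\Pi_s\psi)(0)F]=O_\prec(\eps\bs^{-2}X^{j+1}+\eps\mathcal D).
\]
The second error is absorbed by $z\mathcal D$. The first is $O_\prec(a_s^2X^{j+1})$.

\emph{The tree terms.} Let $\lambda=W^{-\delta}/\ell_s$. By Lemma~\ref{lem:ker}(b), we may replace $\rho$ by $P_\lambda\rho$. Split $\phi_s$ into $P_\lambda\phi_s$ and its high-frequency part, which is $O_\prec(\nu_s)$ by Corollary~\ref{cor:high}.

Each resulting term has the form $(f_1,\sC_uf_2)$, where $f_1,f_2$ are multilinear in these fields and $f_1$ also contains $P_\lambda\rho$. If either factor contains no high-frequency field, its frequencies are $O(\lambda)$, and the term is negligible by Lemma~\ref{lem:ker}(d). All remaining terms contain at least two high-frequency fields. By~\eqref{eq:V}, their integrals are
\[
O_\prec\Big(\int_0^s\bar u^{m-4}\,du\;a^{m-3}\nu_s^2\Big)=O_\prec(\nu_s^2)=O_\prec(a_s^3).
\]

\emph{The loop terms.} Since $d\ge8$, we have $|\cL_u^{m,l}|_u\prec\eps\bar u^{m-5}$. For $m\ge4$ the contribution to $\nabla V_s$ is therefore $O_\prec(\eps\bs^{m-4}a^{m-1})=O_\prec(a_s^3)$. For $m=3$, the contribution at $y$ has the form
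\[
\sum_{c\ge3}\sum_{x,x'}f(x,x')\,\phi_s^{1c}(y+x)\,\phi_s^{c2}(y+x'),
\]
where $f(x,x')=f(-x,-x')$ and
\[
\sum_{x,x'}|f(x,x')|\Big(1+\frac{|x|+|x'|}W\Big)^2\prec\int_0^s\eps\bar u^{-1}du\prec\eps .
\]
Pair $(x,x')$ with $(-x,-x')$. The error in moving both fields to $y$ then consists of second differences and products of two first differences. By Lemma~\ref{lem:ker}(e), it is $O_\prec(\eps W^{2\delta}a^2/\bs)=O_\prec(a_s^3)$. Up to this error, these loops only change the coefficient $\beta^3$ of $\partial_{12}v_3$ to $w=\beta^3+O_\prec(\eps)$.

\emph{The initial terms.} Those with $m\ge5$ contribute $O_\prec(a^4)=O_\prec(a_s^3)$ to $\nabla V_s$. By~\eqref{eq:v}, what remains of the right side of~\eqref{eq:main} is
\[
\sum_y\rho(y)\,\E\Big[F\Big(-2w\,\phi^{13}\phi^{32}+6\beta^4\phi^{13}\phi^{34}\phi^{42}-\frac{\beta^4}3(\phi^{12})^3\Big)\Big],\qquad\phi=\phi_s(y),
\]
with $w$ evaluated at $n=0$. In the first two terms, replace the spin part of $\psi$ by $\beta\rho q$. This costs at most $O(a_s^4(X+a_s)^{j-1})$. Their sum is then at most $O(W^{-\infty})$ by Lemma~\ref{lem:pos}. By~\eqref{eq:flat}, the last term equals
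\[
-\frac{\beta^4}3X^{j+3}+O_\prec(W^{2\delta-1/8}a^3X^j),
\]
and $W^{2\delta-1/8}a^3\le a_s^3$.

Insert these estimates into~\eqref{eq:main} and drop the nonnegative terms remaining on its left side. We obtain
\[
X^{j+3}\prec a_s^2X^{j+1}+a_s^3X^j+a_s^4(X+a_s)^{j-1}.
\]
Hence $X\prec a_s$. As $j$ is arbitrary, $\psi\prec a_s$, and~\eqref{eq:flat} at $y=0$ gives $\phi_s\prec a_s$. This proves~\eqref{eq:goal}, and with it both parts of the proposition.\qed

\end{document}
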